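\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\hh}{\hat{h}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rqu}[thm]{Remark}

\begin{document}

\title[Small points and division points of all orders]{Small points on an elliptic curve and division points of all orders}
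\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over a number field $K$ with non-integral $j$-invariant, and let $\Gamma\subset E(\overline K)$ have finite rank. We prove the degree one form of R\'emond's conjecture for $\Gamma$, provided that division takes place in at most one direction at all but finitely many primes. This covers every torsion-free group of rank one, such as a compatible system of division points of all orders. The proof compares a Diophantine upper bound for a transport distance with the lower bound of Ajtai, Koml\'os and Tusn\'ady.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main result}
Let $E$ be an elliptic curve over a number field $K$, with N\'eron--Tate height $\hh$. For a subgroup $\Gamma\subset E(\overline K)$, let $\Gamma_\dv$ be the group of points $P$ such that $nP\in\Gamma$ for some $n\geq1$. Requiring the prime factors of $n$ to lie in a set $S$ defines the subgroup $\Gamma_{\dv,S}$. The following is the degree one form, for elliptic curves, of \cite[Conjecture 3.4]{Re}.

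\begin{conj}[R\'emond]\label{conj}
Suppose that $E$ has no complex multiplication and that $\Gamma$ has finite rank. Then $\hh$ is bounded below by a positive constant on $E(K(\Gamma))\setminus\Gamma_\dv$.
\end{conj}

The cases of which I am aware are the following.
\begin{itemize}
\item $\Gamma$ is finitely generated, by Northcott's theorem.
\item $K=\Q$ and $\Gamma=E_\tors$, by Habegger \cite{Ha}. The method needs a supersingular prime.
\item $E$ has a place of split multiplicative reduction and $\Gamma=(\Gamma_0)_{\dv,S}$, where $\Gamma_0$ is finitely generated and $S$ is a finite set of large primes. This is due to Plessis \cite[Theorem 4.1]{Pl}.
\end{itemize}
For the multiplicative group, see \cite{Am,CDPT}, where roots are again extracted at finitely many primes. Checcoli and Dill \cite{CD} established a group-theoretic consequence of the conjecture in general.

The descent of \cite{Pl} removes one prime at a time, and the height gap that it provides shrinks as the prime grows. We give a descent whose gap does not depend on the prime. This allows division by all primes at once.

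\begin{thm}\label{main}
Suppose that the $j$-invariant of $E$ is not an algebraic integer. Let $\Gamma_0\subset E(K)$ be a subgroup and let $S$ be a finite set of primes. There is $c>0$ with the following property. Let $\Gamma_0\subset\Gamma\subset(\Gamma_0)_\dv$ be any group such that the $\ell$-torsion of $\Gamma/\Gamma_0$ is cyclic for every prime $\ell\notin S$. Then
\[
\hh(P)\geq c\quad\text{for all } P\in E(K(\Gamma))\setminus\Gamma_\dv .
\]
\end{thm}

If $\Gamma$ is torsion-free of rank one and $R\in\Gamma$ is non-zero, then $\Gamma/\Z R$ embeds in $\Q/\Z$. After enlarging $K$ so that $R\in E(K)$, we obtain the next statement.

\begin{cor}
If the $j$-invariant of $E$ is not integral, then Conjecture \ref{conj} holds for every torsion-free group of rank one. In particular, let $R_1\in E(K)$ have infinite order, and choose points $R_n$ with $mR_{mn}=R_n$ for all $m,n\geq1$. Then every point of $E(K(R_1,R_2,R_3,\dots))$ of small enough height has a non-zero multiple in $\Z R_1$.
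\end{cor}

\begin{rqu}
$a)$ The theorem does not settle Conjecture \ref{conj}. It says nothing about curves with integral $j$-invariant, nor about the full group $(\Gamma_0)_\dv$. I have not tried to make $c$ explicit.

$b)$ The rank of $\Gamma_0$ is arbitrary, and the direction of division may change with $\ell$. It may also be a torsion direction. For example, groups $\Gamma\simeq\Q/\Z$ are allowed over any number field, and no supersingular prime is needed.

$c)$ Taking $\Gamma=(\Gamma_0)_{\dv,S}$ recovers the cases of the conjecture obtained in \cite{Pl}, with no condition on the finite set $S$. The result of \cite{Pl} also allows an infinite unramified base field, which we do not treat.
\end{rqu}

\subsection{Sketch of the proof of Theorem \ref{main}}
Let $\theta$ be an $N$-division point of a point defined over a number field $F$, where $N$ is a power of a large prime $\ell$. Let $P\in E(F(\theta))$ have small height. The main task is to show that $P\in E(F)+\Z\theta$. At a multiplicative place, the Tate uniformization sends the conjugates of $(\theta,P)$ to the real torus $(\R/\Z)^2$. There are about $N^2$ conjugates, but ramification gathers almost all of them into $N$ atoms.

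\textbf{Step 1} (Proposition \ref{transport}). After adding a suitable multiple of $\theta$ to $P$, these atoms are as close to the Haar measure, in transport distance, as the points of a lattice would be. This is proved with an auxiliary section. Differentiating it in the direction of $\theta$ costs a factor $N$ at the infinite places, and we recover that factor from the ramification above $\ell$.

\textbf{Step 2} (Proposition \ref{large}). If $P\notin E(F)+\Z\theta$, equidistribution of small points shows that the atoms behave locally like random points. In dimension two, random points are farther from the Haar measure than a lattice by an unbounded factor \cite{AKT}. This contradicts Step 1.

\textbf{Step 3} (Proposition \ref{finite}). The finitely many remaining primes are removed by a variant of the descent of \cite{Pl}. The Mordell--Weil theorem then finishes the proof.

Several tools are borrowed. Perturbing a canonical metric by a test function goes back to \cite{SUZ}. The differentials of division points were studied by Fontaine \cite{Fo}; a multiplicative analogue of our invariant $j$ appears in \cite{JT}, where it is its smallness that matters. The extra variable in Lemma \ref{leading} adapts a device of Amoroso and David \cite{AD}.

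\section{Preliminaries}
Theorem \ref{main} becomes stronger when $K$ grows. So we assume that $E$ is semistable, that it has split multiplicative reduction at a place $v$ above a prime $p$, and that it carries a differential $\omega$ which is a N\'eron differential at every finite place. We fix an embedding $\overline K\subset\overline{K_v}$.

Absolute values extend the usual ones on $\Q$. A place $u$ of a number field $M$ has weight $n_u=[M_u:\Q_u]/[M:\Q]$. We put $G_M=\Gal(\overline K/M)$, $\T=\R/\Z$ and $\mathbf e(x)=\exp(2\pi ix)$. The symbol $\Av$ denotes a uniform average, and $\Av_\sigma$ is the Haar average over $\sigma\in G_K$. Finally, set
\[
\Delta_M(P)=\max_{\tau\in G_M}\hh(\tau P-P).
\]
We have $\Delta_M(P)\leq4\hh(P)$, and $\Delta_M$ is invariant under translation by $E(M)_\dv$.

Call a prime $\ell>\max\{7,p\}$ \emph{good} if it is unramified in $K$, it does not divide $\mathrm{ord}_v(j(E))$, the curve has good reduction above $\ell$, and $G_K\to\mathrm{Aut}\,E[\ell^\infty]=\GL_2(\Z_\ell)$ is onto. All but finitely many primes are good \cite[Chapter IV]{Se}. We will often work in the following setting.

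\begin{quote}
$(*)$ The prime $\ell$ is good. The finite extension $F/K$ is unramified above $\ell$, and its ramification indices above $v$ are prime to $\ell$. The order $N$ of $\theta\in E(\overline K)$ modulo $E(F)$ is a power of $\ell$, and $N>1$. We put $L=F(\theta)$, $Y=\theta+E[N]$ and $Y'=G_F\theta\subset Y$.
\end{quote}

\subsection{Galois action on a division point}
\begin{lmm}\label{galois}
Assume $(*)$.
\begin{enumerate}[(i)]
\item We have $\#Y'\geq(1-\ell^{-2})\#Y$. Moreover, some $G_F$-orbit $\mathcal G\subset Y'\times Y'$ has density at least $1-2/\ell$ in $Y\times Y$.
\item If $P\in E(L)$ and $\Delta_F(P)=0$, then $P\in E(F)+\Z\theta$.
\end{enumerate}
\end{lmm}
\begin{proof}
If $F_1/K$ is finite and unramified above $\ell$, then $G_{F_1}$ surjects onto $\GL_2(\Z_\ell)$. To see this, we may assume $F_1/K$ Galois. The image is then normal, and its determinant is surjective because it contains the inertia groups above $\ell$. Modulo $\ell$ it is not central, so it contains $\mathrm{SL}_2(\mathbb F_\ell)$. Now apply \cite[IV.3.4, Lemma 3]{Se} to its closed commutator subgroup.

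Put $M=F(\theta,E[\ell^\infty])$ and $G=\Gal(M/F)$. The kernel $U$ of $G\to\GL_2(\Z_\ell)$ acts on $Y$ as a $\GL_2$-stable group of translations, so $U=E[N_0]$ with $N_0\mid N$. A lift $\iota\in G$ of $-1$ has a unique fixed point $\theta_0\in Y$. The conjugates of $\iota$ lie in $U\iota$, whence $G\theta_0=\theta_0+E[N_0]$. Thus $N_0\theta_0\in E(F)$, and $G=U\rtimes G_0$, where $G_0\simeq\GL_2(\Z_\ell)$ is the stabilizer of $\theta_0$.

We may assume that $V=\theta-\theta_0$ has order $N$. If $N_0<N$, this is forced by $(N/\ell)\theta\notin E(F)$. If $N_0=N$, we can choose $\iota$ so that $\theta_0$ is any point of $Y$. Part (i) follows, since $G_0$ is transitive on the points of order $N$ and on the bases of $E[N]$.

In (ii), $P$ has finite order modulo $E(F)$, and we may treat its primary parts separately. Suppose first that this order is prime to $\ell$. The Galois closure $F_1\subset M$ of $F(P)/F$ is then unramified above $\ell$. So the normal subgroup $\Gal(M/F_1)$ surjects onto $\GL_2(\Z_\ell)$. Taking commutators with a lift of $-1$ shows that it contains $U$. Hence $F_1=F$.

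Suppose now that the order is a power of $\ell$. The cocycle $\tau\mapsto\tau P-P\in E[\ell^\infty]$ is a coboundary on $G_0$, because the central element $\iota$ of $G_0$ acts by $-1$. On $U=E[N_0]$ it is an equivariant homomorphism, hence multiplication by an integer $b$. Therefore $P-b\theta_0\in E(F)+E[\ell^\infty]$, and so $P-b\theta\in E(F)+Q$ for some $Q\in E[\ell^\infty]\cap E(L)$. The image of $G_L$ in $\GL_2(\Z_\ell)$ is the stabilizer of $N_0V$, whose only fixed points in $E[\ell^\infty]$ are the multiples of $N_0V$. We are done, since $N_0V=N_0\theta-N_0\theta_0\in\Z\theta+E(F)$.
\end{proof}

\subsection{Differentials}
Assume $(*)$. Let $\cO$ be the ring of integers of a completion of $F$ above $\ell$, and let $\cO'$ be that of a finite extension. Then $\cO'$ is monogenic over $\cO$, and $\Omega_{\cO'/\cO}$ is cyclic, with annihilator the different. For $y\in E(\cO')$, put $j(y)=-\log|\alpha|$, where $\alpha$ generates the annihilator of $y^*\omega\in\Omega_{\cO'/\cO}$. This does not change when $\cO'$ is replaced by a larger ring $\cO''$, because $\Omega_{\cO'/\cO}\otimes\cO''\to\Omega_{\cO''/\cO}$ is injective \cite[\S2]{Fo}. As $\omega$ is invariant, $y\mapsto y^*\omega$ is additive. Hence
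\[
j(y\pm y')\leq\max\{j(y),j(y')\},\qquad j(ny)=\max\{0,\,j(y)+\log|n|\}.
\]
For a place $u\mid\ell$ of $L$, let $j_u$ be $j(\theta)$ computed in $L_u$.

\begin{lmm}\label{different}
We have $\sum_{u\mid\ell}n_uj_u\geq\log N-1$.
\end{lmm}
\begin{proof}
Fix $\cO$; it has $\ell$ as a uniformizer. Let $z$ be a parameter of the formal group, and let $V$ be a point of order $N$ in that group. The series $g=[N](z)/[N/\ell](z)$ has constant term $\ell$, so it is a unit times an Eisenstein polynomial. Its root $z(V)$ is therefore a uniformizer of the field that it generates, and $j(V)=-\log|g'(z(V))|$. The series $[N]'(z)$ is $N$ times a unit, and $|z((N/\ell)V)|\geq\ell^{-1/(\ell-1)}$. Thus
\[
j(V)\geq\log N-\frac{\log\ell}{\ell-1}.
\]
Let $y\in Y$ and $i\geq0$. If $j(y+nV)$ and $j(y+n'V)$ are both less than $j(V)-i\log\ell$, then $\ell^{i+1}\mid n-n'$. So $j<j(V)-i\log\ell$ holds on a subset of $Y$ of density at most $\ell^{-i-1}$; this subset is empty if $\ell^i\geq N$. Summing over $i$ shows that the mean of $\log N-j$ on $Y$ is at most $2\log\ell/(\ell-1)$. This function is non-negative, as $Ny\in E(\cO)$ for $y\in Y$. By Lemma \ref{galois}(i), its mean on $Y'$ is at most $1$. It remains to average over the places of $F$ above $\ell$.
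\end{proof}

\begin{lmm}\label{leading}
Let $\mathcal A$ be a smooth separated $\cO$-scheme, let $x\in\mathcal A(\cO')$, and put $\cN=\ker(x^*\Omega_{\mathcal A/\cO}\to\Omega_{\cO'/\cO})$. Suppose that a section $s$ of a line bundle $\cL$ on $\mathcal A$ vanishes to order $\delta$ at $x$ on the generic fibre. Then its leading form lies in $\Sym^\delta\cN\otimes x^*\cL$.
\end{lmm}
\begin{proof}
Write $\cO'=\cO[z_0]$. Then $(x,z_0)$ is a closed immersion of $\mathrm{Spec}\,\cO'$ into $\mathcal B=\mathcal A\times\mathbb A^1$. Let $I$ be its ideal. Both schemes are regular, so the modules $I^i/I^{i+1}=\Sym^i(I/I^2)$ are free over $\cO'$. Consequently the pull-back of $s$ to $\mathcal B$ lies in $I^\delta\cL$, and its leading form lies in $\Sym^\delta(I/I^2)\otimes x^*\cL$. By the conormal sequence,
\[
I/I^2=\ker\bigl(x^*\Omega_{\mathcal A/\cO}\oplus\cO'dz\to\Omega_{\cO'/\cO}\bigr).
\]
The elements of $I/I^2$ not involving $dz$ form a direct summand, equal to $\cN$. The leading form does not involve $dz$, and the lemma follows.
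\end{proof}

\subsection{Tate curves and canonical metrics}
Let $\phi:\overline{K_v}^*/q^\Z\to E(\overline{K_v})$ be the Tate uniformization and put $\kappa=-\log|q|_v>0$. The formula $t(\phi(z))=\log|z|_v/\log|q|_v$ defines a homomorphism $t:E(\overline{K_v})\to\T$, which is invariant under $\Gal(\overline{K_v}/K_v)$.

Under $(*)$, a point $P\in E(L)$ determines a map $\rho:Y'\to E(\overline K)$ by $\rho(\tau\theta)=\tau P$ for $\tau\in G_F$.

\begin{lmm}\label{atoms}
Let $\sigma\in G_K$. For $i\in\Z/N\Z$, put $Y_i=\{y\in Y: t(\sigma y)=t(\sigma\theta)+i/N\}$. For all but at most $2N/\ell$ indices $i$, we have $Y_i\subset Y'$ and $y\mapsto t(\sigma\rho(y))$ is constant on $Y_i$.
\end{lmm}
\begin{proof}
Put $F'=(\sigma F)K_v$ and write $\sigma\theta=\phi(z)$, so that $z^N\in F'$. The set $\sigma Y_i$ is the image under $\phi$ of the roots of $X^N-z^Nq^i$. The valuation of $q$ in $F'$ is prime to $\ell$. For all but $N/\ell$ indices the same is true of $z^Nq^i$, and then the polynomial is irreducible over $F'$. For such $i$, the set $\sigma Y_i$ is one orbit of $\Gal(\overline{K_v}/F')$. So either $Y_i$ is disjoint from $Y'$, or $Y_i$ has both required properties. By Lemma \ref{galois}(i), the first case occurs at most $N/\ell^2$ times.
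\end{proof}

We denote the constant by $f_\sigma(i)$, and we put $f_\sigma(i)=0$ for the exceptional indices.

Equip the line bundle $\cO(O)$ on $E$, rigidified by $\omega$, with its canonical metrics. We use the following standard facts; see \cite[\S9.5]{BG} and \cite[Chapter VI]{Si}.
\begin{enumerate}[(M1)]
\item If $s_0$ is a non-zero algebraic vector in the fibre at $y$, then $\hh(y)=-\sum_un_u\log\|s_0\|_u$. There is an isometry $[b]^*\cO(O)\simeq\cO(O)^{b^2}$.
\item At an infinite place $u$, the pull-back by $z\mapsto y+\exp_E(z)$, where $\omega=dz$, has a holomorphic frame of norm $\exp(-\beta_u|z|^2)$. Here $0<\beta_u\leq\beta$, with $\beta$ depending only on $(E,\omega)$.
\item At a finite place, there is an analytic frame of constant norm on each translate of the formal group. At a place of good reduction the metric is the model metric.
\item The pull-back by $\phi$ has a frame over $K_v$ whose norm at $|z|=|q|^\xi$ is a constant times $\exp(-\kappa(\xi^2-\xi)/2)$. In this frame, sections satisfy $f(qz)=-z^{-1}f(z)$.
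\end{enumerate}

\subsection{Equidistribution and optimal matching}
If $(Q_n)$ is a sequence of distinct points with $\hh(Q_n)\to0$, then the images under $t$ of their Galois orbits equidistribute in $\T$; see \cite[Corollaire 5.5]{CL} and \cite{BP}. We use this in the following equivalent form.

\begin{thm}[Chambert-Loir]\label{equi}
Let $f$ be continuous on $\T$ and let $\eta>0$. There are $\varepsilon>0$ and a finite $G_K$-stable set $\mathcal F\subset E_\tors$ such that $|\Av_\sigma f(t(\sigma Q))-\int f|\leq\eta$ whenever $Q\notin\mathcal F$ and $\hh(Q)\leq\varepsilon$.
\end{thm}

For $y\in\T^m$, define
\[
\Psi_m(y)=\sup_g\Bigl(\frac1m\sum_{i=1}^mg(i/m,y_i)-\int g\Bigr),
\]
where $g$ runs over the $1$-Lipschitz functions on $[0,1]\times\T$ that vanish on the boundary. The function $\Psi_m$ is continuous and non-negative. It is unchanged when the same element is added to all the $y_i$.

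\begin{lmm}\label{akt}
We have $\sqrt m\int_{\T^m}\Psi_m\to\infty$ as $m\to\infty$.
\end{lmm}
\begin{proof}
For independent uniform points $(x_i,y_i)$, $1\leq i\leq m$, consider the expectation of
\[
\sup_g\Bigl(\frac1m\sum_ig(x_i,y_i)-\int g\Bigr).
\]
If $g$ runs over the $1$-Lipschitz functions on the unit square, this expectation is $\gg\sqrt{(\log m)/m}$. This is the theorem of Ajtai, Koml\'os and Tusn\'ady \cite{AKT}, in its Kantorovich--Rubinstein dual form. The same bound holds on $\T^2$, because folding $\T^2$ onto the square is $2$-Lipschitz and preserves measure.

On $\T^2$ we may normalize $g$ so that $|g|\leq1$. Put $\chi(x)=2\,\mathrm{dist}(x,\Z)$. Then $\chi g$ and $(1-\chi)g$ are $3$-Lipschitz, and they vanish on $x=0$ and on $x=1/2$ respectively. By translation invariance, the bound therefore persists when $g$ is required to vanish on $x=0$. Finally, order the points by their first coordinate in $[0,1)$. The $y_i$ remain independent and uniform, and the expectation of $|x_i-i/m|$ is $O(m^{-1/2})$. Hence $\sqrt m\int\Psi_m\geq c_1\sqrt{\log m}-c_2$ with absolute constants $c_1,c_2>0$.
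\end{proof}

The Gowers norm of $g:\Z/N\Z\to\mathbb C$ is defined by
\[
\|g\|_{U^m}^{2^m}=\Av_{b,h_1,\dots,h_m}\prod_{\epsilon\in\{0,1\}^m}\mathcal C^{|\epsilon|}g(b+\epsilon\cdot h),
\]
where $\mathcal C$ is complex conjugation.

\begin{lmm}\label{gowers}
Let $N$ be a power of a prime $\ell>m\geq2$, and let $g_1,\dots,g_m$ be functions on $\Z/N\Z$ bounded by $1$. Then $\Av_c\bigl|\Av_b\prod_ig_i(b+ic)\bigr|\leq\min_i\|g_i\|_{U^m}$.
\end{lmm}
\begin{proof}
The generalized von Neumann inequality \cite[\S11.1]{TV} states that $|\Av_{b,c}\prod_ig_i(b+ic)|\leq\min_i\|g_i\|_{U^{m-1}}$. Apply it to the functions $g_i(\cdot+h)\overline{g_i}$ and average over $h$. By H\"older's inequality, this gives $\Av_c|\Av_b\prod_ig_i(b+ic)|^2\leq\min_i\|g_i\|_{U^m}^2$.
\end{proof}

\section{A transport inequality}
Assume $(*)$ and let $1\leq m\leq N$ be an integer. Give $\T^2$ the flat metric defined by
\[
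|\xi|^2=\frac{N^2}{m}\xi_1^2+m\xi_2^2 .
\]
It has area $N$. For a probability measure $\mu$ on $\T^2$, put $W(\mu)=\sup_\varphi(\int\varphi\,d\mu-\int\varphi)$. Here $\varphi$ runs over the $1$-Lipschitz functions, and $\int\varphi$ is the mean for the Haar probability measure.

Let $A=E^2$. For $x\in A(L)$ and $\sigma\in G_K$, let $\mu_\sigma(x)$ be the distribution of $(t\times t)(\sigma\tau x)$ for $\tau\in G_F$. It depends only on the place of $F$ above $v$ induced by $\sigma$.

\begin{prop}\label{transport}
There is a constant $C$, depending only on $E,K,v$ and $\omega$, with the following property. If $P\in E(L)$ and $\Delta_F(P)\leq1/m$, then some integer $a$ satisfies
\[
\Av_\sigma W\bigl(\mu_\sigma(\theta,P+a\theta)\bigr)\leq C.
\]
\end{prop}

We begin by choosing $a$. Put $x=(\theta,P)$, and let $\omega_1,\omega_2$ be the two pull-backs of $\omega$ to $A$. For a non-zero form $\eta=\eta_1\omega_1+\eta_2\omega_2$ over a finite extension of $L$, we define local norms as follows.
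\begin{itemize}
\item If $u$ is infinite, $\|\eta\|_{a,u}=\max\{\sqrt m\,|\eta_1-a\eta_2|_u/N,\ |\eta_2|_u/\sqrt m\}$.
\item If $u\nmid\ell$ is finite, $\|\eta\|_{a,u}=\max\{|\eta_1|_u,|\eta_2|_u\}$.
\item If $u\mid\ell$, the unit ball is the lattice $\cN$ attached to $x$ over $L_u$ in Lemma \ref{leading}, after extension of scalars.
\end{itemize}
In the last case we have $\|\eta\|_{a,u}\geq|\eta_2|_u$ and $\|\omega_1\|_{a,u}=e^{j_u}$. We also have $|\eta\wedge\eta'|_u\leq e^{-j_u}\|\eta\|_{a,u}\|\eta'\|_{a,u}$, because the quotient of $x^*\Omega_{\mathcal A/\cO}$ by $\cN$ contains the module generated by $\theta^*\omega$. The height $h_a(\eta)=\sum_un_u\log\|\eta\|_{a,u}$ depends only on the line spanned by $\eta$.

\begin{lmm}\label{shear}
There is $a\in\{0,\dots,N\}$ such that $h_a(\eta)\geq-2$ for every non-zero $\eta$.
\end{lmm}
\begin{proof}
At an infinite place, $|\eta\wedge\eta'|\leq2N\|\eta\|_a\|\eta'\|_a$. If $\eta$ and $\eta'$ are independent, the product formula and Lemma \ref{different} therefore give
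\begin{equation}\label{twolines}
h_a(\eta)+h_a(\eta')\geq-1-\log2 .
\end{equation}
Since $m\leq N$, we also have $h_{a+1}\leq h_a+\log2$.

Suppose that for each $a$ some line has $h_a<-2$. By \eqref{twolines}, the lines for $a$ and $a+1$ coincide. So a single $\eta$ satisfies $h_0(\eta)<-2$ and $h_N(\eta)<-2$. If $\eta_2=0$, then $h_0(\eta)=\sum_{u\mid\ell}n_uj_u+\log(\sqrt m/N)\geq-1$, a contradiction. Assume $\eta_2\neq0$. The inequality $N|\eta_2|\leq|\eta_1|+|\eta_1-N\eta_2|$ gives $|\eta_2|^2\leq2\|\eta\|_0\|\eta\|_N$ at the infinite places. At the finite places this holds without the factor $2$. Hence $h_0(\eta)+h_N(\eta)\geq-\log2$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transport}]
Take $a$ from Lemma \ref{shear}. The automorphism $(y_1,y_2)\mapsto(y_1,y_2+ay_1)$ of $A$ replaces $P$ by $P+a\theta$ and $h_a$ by $h_0$, and it does not change $\Delta_F(P)$. So we may assume $a=0$.

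For each place $w\mid v$ of $F$, let $\mu_w$ be the corresponding measure and choose a $1$-Lipschitz function $\varphi_w\geq0$. It suffices to bound $\sum_wn_w(\int\varphi_w\,d\mu_w-\int\varphi_w)$ by a constant depending only on $E,K,v,\omega$.

\underline{The line bundle.} Put $D=[L:F]$. The map $\psi(y)=Dy-\mathrm{Tr}_{L/F}(x)$ is a finite morphism $A\to A$ over $F$. Let
\[
\cM=\cO(O)^{N^2}\boxtimes\cO(O)^{m^2},\qquad\cL=\psi^*\cM,
\]
with the induced metrics. For $k\geq1$ put $T=kD^2m$. Then $\cL^k$ has bidegree $(d_1,d_2)=(TN^2/m,Tm)$, and its space of sections has dimension $d_1d_2$. The point $\psi(x)$ is a sum of $D$ differences $x-\tau x$ with $\tau\in G_F$. Its first coordinate is thus torsion, and its second has height at most $D^2\Delta_F(P)$. Therefore
\begin{equation}\label{heightx}
h_{\cL^k}(x)\leq km^2D^2\Delta_F(P)\leq T.
\end{equation}
From now on $k\to\infty$, with all the other data fixed.

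\underline{A small basis.} For arbitrarily large $k$, the space $H^0(A_F,\cL^k)$ has a basis whose sup norms are at most $1$ at the finite places and at most $e^T$ at the infinite places.

Indeed, by (M1), $\cL^{b^2}$ is isometric to the pull-back of $\cM$ by the finite map $[b]\circ\psi$. So $\bigoplus_iH^0(\cL^{b^2i})$ is a finite module over the finitely generated algebra $\bigoplus_iH^0(\cM^i)$. Choose homogeneous generators of both, and multiply them by integers to make their norms at most $1$ at the finite places. Their products span $H^0(\cL^{b^2i})$ and have archimedean norms at most $C_bC_0^i$, where $C_0$ does not depend on $b$. Now take $b$ large, and then $i$ large.

Let $\Lambda$ be the $\cO_F$-module spanned by such a basis.

\underline{The auxiliary section.} Fix $w\mid v$. By (M4), a section $s\in\Lambda$ is a Laurent series $\sum_{\nu\in\Z^2}c_\nu z^\nu$ over $F_w$ in a frame of norm $e^{-g(\xi)}$. Here $|z_i|=|q|^{\xi_i}$, and $g$ is a quadratic polynomial with leading part $\kappa T|\xi|^2/2$. Completing the square, we find that the term of index $\nu$ has norm
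\[
b_\nu(s)\exp\bigl(-\kappa T|\xi-\xi_\nu|^2/2\bigr),\qquad\xi_\nu=\xi_0-(\nu_1/d_1,\nu_2/d_2),
\]
where $b_\nu(s)$ is $|c_\nu|$ times a factor independent of $s$. Cauchy's inequality gives $b_\nu(s)\leq1$. Multiplying $z_1$ or $z_2$ by $q$ permutes the terms isometrically, so $b_\nu(s)$ depends only on $\nu$ modulo $(d_1,d_2)$. We impose the $d_1d_2$ conditions
\[
b_\nu(s)\leq\exp\bigl(-T\varphi_w(\xi_\nu)-T/(2\kappa)\bigr).
\]
As $\varphi_w$ is $1$-Lipschitz and $1/(2\kappa)+\kappa r^2/2\geq r$ for all real $r$, they imply
\begin{equation}\label{tatebound}
\|s(y)\|_w\leq\exp\bigl(-T\varphi_w((t\times t)(y))\bigr)\quad\text{for all }y\in A(\overline{F_w}).
\end{equation}

Each condition defines a subgroup of $\Lambda$ whose index has logarithm at most $[F_w:\Q_p]\,T(\varphi_w(\xi_\nu)+1/(2\kappa))+O(1)$. The $\xi_\nu$ form a grid in $\T^2$ whose mesh tends to $0$. The group $\Lambda$ has rank $n=[F:\Q]d_1d_2$, and a subgroup of index $I$ in $\Z^n$ contains a non-zero vector with coordinates at most $I^{1/n}$ in absolute value. Using a fixed $\Z$-basis of $\cO_F$, we obtain a non-zero $s\in\Lambda$ that satisfies \eqref{tatebound} for all $w$ and whose largest archimedean sup norm $\|s\|_\infty$ satisfies
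\begin{equation}\label{supbound}
\frac{\log\|s\|_\infty}{T}\leq1+\frac1{2\kappa}+\sum_{w\mid v}n_w\int\varphi_w+o(1).
\end{equation}

\underline{The product formula.} Let $\delta\geq0$ be the order of vanishing of $s$ at $x$. Its leading form is a binary form. Over a finite extension of $L$ it factors as $\eta^{(1)}\cdots\eta^{(\delta)}\otimes s_0$, with $s_0$ in the fibre of $\cL^k$ at $x$. Put $\Pi_u=\|s_0\|_u\prod_i\|\eta^{(i)}\|_{0,u}$. By (M1), \eqref{heightx} and Lemma \ref{shear},
\begin{equation}\label{lower}
\sum_un_u\log\Pi_u\geq-T-2\delta .
\end{equation}

At a finite place $u\nmid\ell$, use (M3), Cauchy's inequality and Gauss's lemma. They bound $\Pi_u$ by the supremum of $\|s\|_u$ on the translate by $x$ of the formal group of $A$. Thus $\Pi_u\leq1$. Since $t\times t$ is constant on this translate, \eqref{tatebound} gives moreover
\[
\sum_{u\mid v}n_u\log\Pi_u\leq-T\sum_{w\mid v}n_w\int\varphi_w\,d\mu_w .
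\]
At $u\mid\ell$, the section $s$ is integral and defined over $F$. Lemma \ref{leading} and Gauss's lemma give $\Pi_u\leq1$.

At an infinite place, use the frame (M2) centred at $x$. On the bidisc $|z_1|\leq r\sqrt m/N$, $|z_2|\leq r/\sqrt m$, the function representing $s$ is bounded by $\|s\|_\infty e^{2\beta Tr^2}$. So is its homogeneous part of degree $\delta$. By Jensen's formula, the geometric mean of the modulus of this part on the distinguished boundary is $r^\delta\Pi_u$. With $r=e^2$ we get
\[
\log\Pi_u\leq\log\|s\|_\infty+2e^4\beta T-2\delta .
\]

Insert these bounds and \eqref{supbound} in \eqref{lower}. The terms in $\delta$ cancel. Dividing by $T$ and letting $k\to\infty$ yields
\[
\sum_{w\mid v}n_w\Bigl(\int\varphi_w\,d\mu_w-\int\varphi_w\Bigr)\leq2+\frac1{2\kappa}+2e^4\beta .\qedhere
\]
\end{proof}

\section{Two descent arguments}
\subsection{Large primes}
The constants in the next proposition do not depend on $\ell$, $N$, $F$ or $\theta$.

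\begin{prop}\label{large}
There are $\ell_0$ and $\varepsilon>0$ with the following property. Assume $(*)$ with $\ell\geq\ell_0$. If $P\in E(L)$ and $\Delta_F(P)\leq\varepsilon$, then $P\in E(F)+\Z\theta$.
\end{prop}
\begin{proof}
By Lemma \ref{akt}, we can fix $m\geq2$ with $\sqrt m\int\Psi_m>2C+4$. By Fej\'er's theorem, we can fix a trigonometric polynomial $\sum_{\mathbf k}\alpha_{\mathbf k}\mathbf e(\mathbf k\cdot y)$, with $\alpha_{\mathbf 0}=\int\Psi_m$, that approximates $\Psi_m$ uniformly within $1/\sqrt m$. We take $\varepsilon\leq1/m$ and $\ell_0>2m$; further conditions will depend only on $E,K,v$ and these choices. By Lemma \ref{galois}(ii), it is enough to derive a contradiction from $0<\Delta_F(P)\leq\varepsilon$.

\underline{The functions $f_\sigma$ are Gowers uniform.} The number $\Delta=\hh(\rho(y)-\rho(y'))$ is the same for all $(y,y')$ in the orbit $\mathcal G$, and $\Delta\leq\varepsilon$. Each $y\in Y'$ is paired in $\mathcal G$ with more than half of $Y$, so any two points of $Y'$ have a common partner. As $\Delta_F(P)>0$, it follows that $\Delta>0$.

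Consider a random cube $(y+\epsilon\cdot h)_{\epsilon\in\{0,1\}^m}$, with $y\in Y$ and $h\in E[N]^m$. Any two distinct vertices form a uniform pair in $Y\times Y$. So, with probability $1-O_m(1/\ell)$, all these pairs lie in $\mathcal G$. Call such a cube \emph{generic}, and attach to it the point
\[
Q=\sum_\epsilon(-1)^{|\epsilon|}\rho(y+\epsilon\cdot h).
\]
The points $\rho(y+\epsilon\cdot h)$ all have the same height, and their mutual N\'eron--Tate pairings are all equal. Expanding gives $\hh(Q)=2^{m-1}\Delta$. Thus $Q$ is not torsion, and $\hh(Q)\leq2^{m-1}\varepsilon$.

For each $\sigma$, the index map $Y\to\Z/N\Z$ of Lemma \ref{atoms} is affine and onto, so it sends a uniform cube to a uniform cube. That lemma gives, for every integer $k$,
\[
\|\mathbf e(kf_\sigma)\|_{U^m}^{2^m}=\Av_{\text{generic cubes}}\,\mathbf e\bigl(k\,t(\sigma Q)\bigr)+O_m(1/\ell).
\]
Average over $\sigma$ and apply Theorem \ref{equi} to each $Q$. For fixed $k\neq0$, the mean $\Av_\sigma\|\mathbf e(kf_\sigma)\|_{U^m}$ becomes as small as we wish once $\varepsilon$ is small and $\ell_0$ is large.

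Put
\[
B_\sigma(c)=\sum_{\mathbf k\neq\mathbf 0}|\alpha_{\mathbf k}|\,\Bigl|\Av_{b\in\Z/N\Z}\prod_{i=1}^m\mathbf e\bigl(k_if_\sigma(b+ic)\bigr)\Bigr| .
\]
By Lemma \ref{gowers}, we can fix $\varepsilon$ and $\ell_0$ so that $\Av_c\Av_\sigma B_\sigma(c)\leq1/(2\sqrt m)$. More than half of the classes modulo $N$ are units. Hence some unit $c$ satisfies
\begin{equation}\label{goodc}
\sqrt m\,\Av_\sigma B_\sigma(c)\leq1 .
\end{equation}

\underline{The transport distance is large.} Choose an integer $c'$ with $cc'\equiv1\pmod N$, and put $\theta'=c'\theta$. This point satisfies $(*)$ with the same $N$ and $L$. Let $a$ be any integer and write $\mu_\sigma=\mu_\sigma(\theta',P+a\theta')$. By Lemma \ref{atoms}, $\mu_\sigma$ shares mass at least $1-2/\ell$ with the uniform measure on the $N$ points
\[
\bigl(x_i,\ f_\sigma(ci)+ax_i\bigr),\qquad x_i=t(\sigma\theta')+i/N .
\]

Cut $\lfloor N/m\rfloor$ consecutive cylinders $[x_b,x_{b+m}]\times\T$ out of $\T^2$. Each is a copy of $[0,1]\times\T$ dilated by $\sqrt m$. On each, take a test function from the definition of $\Psi_m$ and multiply it by $\sqrt m$. Extended by zero, these functions glue to a $1$-Lipschitz function on $\T^2$ of oscillation at most $\sqrt m$. The cylinders cover at least half of $\T^2$, and $2\sqrt m/\ell\leq1$. Optimizing the test functions and averaging over the position of the first cylinder gives
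\[
W(\mu_\sigma)\geq\frac{\sqrt m}2\,\Av_b\Psi_m\Bigl(\bigl(f_\sigma(b+ic)+ai/N\bigr)_{1\leq i\leq m}\Bigr)-1 .
\]
Here we used the invariance of $\Psi_m$ under common translations.

Now replace $\Psi_m$ by the trigonometric polynomial. The shifts $ai/N$ only multiply its coefficients by numbers of modulus one, so
\[
W(\mu_\sigma)\geq\frac12\Bigl(\sqrt m\int\Psi_m-1-\sqrt m\,B_\sigma(c)\Bigr)-1 .
\]
By \eqref{goodc} and the choice of $m$, we get $\Av_\sigma W(\mu_\sigma)>C$ for every $a$. This contradicts Proposition \ref{transport} applied to $\theta'$ and $P$.
\end{proof}

\subsection{Finitely many primes}
As in \cite{Pl}, we now apply equidistribution to elements of a decomposition group that have boundedly many conjugates. Working with several layers of the division tower at once avoids any condition on the primes.

\begin{prop}\label{finite}
Let $\Gamma_0\subset E(K)$ be a subgroup and let $S$ be a finite set of primes. Put $K_\infty=K((\Gamma_0)_{\dv,S})$. There are $\varepsilon'>0$ and a finite extension $K_1/K$ such that every $P\in E(K_\infty)$ with $\Delta_K(P)\leq\varepsilon'$ lies in $E(K_1)+(\Gamma_0)_\dv$.
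\end{prop}
\begin{proof}
Replacing $\Gamma_0$ by a complement of its torsion subgroup changes neither $K_\infty$ nor $(\Gamma_0)_\dv$, so we assume that $\Gamma_0$ is free. We may also enlarge $K$ so that $[\ell^2]^{-1}\Gamma_0\subset E(K)$ for all $\ell\in S$. Then $G=\Gal(K_\infty/K)$ is the product of the pro-$\ell$ groups $G_\ell=\Gal(K((\Gamma_0)_{\dv,\{\ell\}})/K)$. The decomposition group $Z\subset G$ at $v$ is likewise the product of its projections $Z_\ell$.

Fix $\ell\in S$. Let $T_\ell$ be the Tate module. Put $\Lambda_\ell=\varprojlim([\ell^n]^{-1}\Gamma_0)/\Gamma_0$, a free $\Z_\ell$-module containing $T_\ell$ as a direct summand, and put $\fg=\mathrm{Hom}(\Lambda_\ell,T_\ell)$. The action on $\Lambda_\ell$ embeds $G_\ell$ in $1+\fg$. The image is open, by Serre's theorem \cite[Chapter IV]{Se} and Kummer theory \cite[Theorems 1 and 2]{Be}. So $G(n)=1+\ell^n\fg$ is a normal subgroup of $G$ for $n$ large. It is enough to prove the following claim.

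\emph{There are $n_\ell$ and $\varepsilon_\ell>0$ such that, if $n>n_\ell$, if $G(n)$ fixes $P\in E(K_\infty)$ and if $\Delta_K(P)\leq\varepsilon_\ell$, then $G(n-1)$ fixes $P-R$ for some $R\in[\ell^n]^{-1}\Gamma_0$.}

Indeed, $R$ is fixed by the other factors of $G$, and $\Delta_K(P-R)=\Delta_K(P)$. Repeated use of the claim then proves the proposition, with $K_1$ the fixed field of $\prod_\ell G(n_\ell)$.

\underline{Linear algebra.} Let $e_0\in T_\ell$ generate the line given by $\phi(\mu_{\ell^\infty})$. By the Tate uniformization, every element of $Z_\ell$ has the form $1+e_0\otimes\xi$, with $\xi$ a linear form on $\Lambda_\ell$. Its cyclotomic character is $1+\xi(e_0)$. Choose one, $1+X_0$, with $X_0=e_0\otimes\xi_0$ and $\xi_0(e_0)\neq0$. The closed subgroup that it generates is $1+\Z_\ell X_0$.

Since $G_\ell$ is open, the pairs $(ge_0,\xi_0g^{-1})$ with $g\in G_\ell$ fill an open subset of the hypersurface $\xi(e)=\xi_0(e_0)$. A polynomial in $(e,\xi)$ that is linear in $\xi$ and vanishes on these pairs is therefore zero. This has two consequences.

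First, the elements $gX_0g^{-1}$ span a submodule containing $\ell^{c_0}\fg$, for some $c_0\geq0$.

Second, let $\lambda:\fg\to T_\ell$ be linear, with $\lambda(gX_0g^{-1})\wedge ge_0=0$ for all $g$. Then $\lambda(e\otimes\xi)\wedge e=0$ identically, so $e\mapsto\lambda(e\otimes\xi)$ is a scalar depending linearly on $\xi$. In other words, $\lambda(X)=X\gamma$ for some $\gamma\in\Lambda_\ell$. By compactness, there is $c_1\geq1$ such that, for all linear $\lambda$,
\begin{equation}\label{rigid}
\begin{gathered}
\text{if }\lambda(gX_0g^{-1})\wedge ge_0\equiv0\pmod{\ell^{c_1}}\text{ for all }g\in G_\ell,\\
\text{then there is }\gamma\in\Lambda_\ell\text{ with }\lambda(X)\equiv X\gamma\pmod\ell\text{ for all }X\in\fg .
\end{gathered}
\end{equation}

\underline{Equidistribution.} Put $c=c_0+c_1$ and let $n\geq2c$ be large. The map $X\mapsto\sigma_X=1+\ell^{n-c}X$ induces an isomorphism $\fg/\ell^c\fg\simeq G(n-c)/G(n)$. Let $P'$ be a conjugate of $P$ and put $Q=\sigma_{X_0}P'-P'$. Suppose that the $\ell$-component of $g\in G$ lies in $1+\ell^c\fg$. Then $g$ commutes with $\sigma_{X_0}$ modulo $G(n)$. Since $\sigma_{X_0}\in Z$, we get
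\[
t(gQ)=t(\sigma_{X_0}gP')-t(gP')=0 .
\]
These $g$ form a subgroup whose index $B$ does not depend on $n$. Apply Theorem \ref{equi} with $\eta=1/(3B)$ to a function $f\geq0$ with $f(0)=1$ and $\int f\leq1/(3B)$. If $\varepsilon_\ell$ is small enough, then $Q$ lies in a finite $G_K$-stable set $\mathcal F$ of torsion points that does not depend on $n$ or $P$. We take $n_\ell$ so large that $G(n-c)$ fixes $\mathcal F\cap E(K_\infty)$.

\underline{Descent.} Consider the $X\in\fg$ for which $\sigma_XP-P$ is a torsion point fixed by $G(n-c)$. They form a group, on which $\lambda_0(X)=\sigma_XP-P$ is additive. This group contains $\ell^c\fg$, where $\lambda_0$ vanishes. It also contains every $gX_0g^{-1}$, because $\lambda_0(gX_0g^{-1})=gQ$ with $P'=g^{-1}P$. So it contains $\ell^{c_0}\fg$, and $\lambda_0$ takes values in $E[\ell^c]=T_\ell/\ell^cT_\ell$. Since $t(Q)=0$, the point $\lambda_0(gX_0g^{-1})$ is a multiple of $ge_0$ modulo $\ell^c$.

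The map $X\mapsto\lambda_0(\ell^{c_0}X)$ is killed by $\ell^{c_1}$. It can thus be written as $\ell^{c_0}\lambda(X)$ modulo $\ell^c$, with $\lambda:\fg\to T_\ell$ linear. This $\lambda$ satisfies the hypothesis of \eqref{rigid}. Take the resulting $\gamma$, and let $R\in[\ell^n]^{-1}\Gamma_0$ represent $\gamma$ modulo $\ell^n$. For $\sigma=1+\ell^{n-1}X$, both $\sigma P-P$ and $\sigma R-R$ equal the class of $X\gamma$ in $T_\ell/\ell T_\ell=E[\ell]$. So $G(n-1)$ fixes $P-R$, as claimed.
\end{proof}

\section{Proof of Theorem \ref{main}}
Enlarge $S$ so that every prime outside $S$ is good and at least $\ell_0$. Let $\varepsilon$ be given by Proposition \ref{large}, and let $\varepsilon'$ and $K_1$ be given by Proposition \ref{finite}. None of them depends on $\Gamma$. Take $P\in E(K(\Gamma))$ with $4\hh(P)\leq\min\{\varepsilon,\varepsilon'\}$. Then
\begin{equation}\label{variance}
\Delta_K(P-R)\leq\min\{\varepsilon,\varepsilon'\}\quad\text{for all }R\in\Gamma_\dv .
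\end{equation}

The point $P$ is defined over $K(\Gamma')$ for some $\Gamma_0\subset\Gamma'\subset\Gamma$ with $\Gamma'/\Gamma_0$ finite. The hypothesis on $\Gamma$ lets us write
\[
\Gamma'=\Gamma_S+\Z\theta_1+\dots+\Z\theta_r .
\]
Here $\Gamma_0\subset\Gamma_S\subset(\Gamma_0)_{\dv,S}$, the order of $\theta_i$ modulo $\Gamma_0$ is a power of a prime $\ell_i\notin S$, and the $\ell_i$ are distinct. Put $F_i=K(\Gamma_S,\theta_1,\dots,\theta_i)$.

We have $F_{i-1}\subset K([n]^{-1}\Gamma_0)$ for some $n$ prime to $\ell_i$. This extension of $K$ is unramified above $\ell_i$, where $E$ has good reduction. Above $v$, it is obtained by adjoining the $n$th roots of unity and $n$th roots of elements of $K_v^*$. So its ramification indices there divide a power of $np(p-1)$, and they are prime to $\ell_i$. Therefore either $F_i=F_{i-1}$, or $(\ell_i,F_{i-1},\theta_i)$ satisfies $(*)$.

By \eqref{variance}, we can apply Proposition \ref{large} successively for $i=r,\dots,1$. This gives $P\in E(F_0)+\Gamma$. Proposition \ref{finite} then gives $P=P_1+R$ with $P_1\in E(K_1)$ and $R\in\Gamma_\dv$.

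By the Mordell--Weil theorem, the image of $E(K_1)$ in the Euclidean space $(E(K_1)\otimes\R)/(\Gamma_0\otimes\R)$ is a lattice. So there is $c'>0$ such that its non-zero vectors have squared length at least $c'$. The image of $P_1$ has squared length at most $\hh(P)$. If $\hh(P)<c'$, this image is zero, and $P\in\Gamma_\dv$. The theorem follows with $c=\min\{\varepsilon/4,\varepsilon'/4,c'\}$. \qed

\end{document}
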